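\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\id}{\mathit{id}}
\newcommand{\Ham}{\operatorname{Ham}_c}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\CA}{\mathcal A}
\newcommand{\CD}{\mathcal D}
\newcommand{\CF}{\mathcal F}
\newcommand{\CS}{\mathcal S}
\newcommand{\CT}{\mathcal T}

\begin{document}

\title[Density of hypersurfaces without closed characteristics]{Thin Plugs and $C^0$-Density of Hypersurfaces without Closed Characteristics}
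\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove a Hamiltonian version of Wilson's theorem: every closed connected orientable hypersurface in a symplectic manifold of dimension at least six is carried, by an arbitrarily $C^0$-small isotopy, to a smooth hypersurface without closed characteristics. The theorem of Ginzburg and Herman gives this when the original hypersurface has finitely many closed characteristics. The new characteristic flow can also be made ergodic. In dimension four we obtain an ergodic hypersurface with finitely many closed characteristics. The proof uses arbitrarily thin symplectic plugs with prescribed discontinuous monodromy.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}
\label{sec:main}

\subsection{Introduction}

The subject of this paper is the question of which hypersurfaces in a symplectic manifold can be cleared of closed characteristics by a $C^0$-small perturbation. We show that in dimensions $2n\geq 6$ every closed orientable hypersurface can, whatever its dynamics.

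The model for such a statement is Wilson's theorem, \cite{Wi}: a non-vanishing vector field on a closed manifold of dimension at least four is homotopic to one without periodic orbits. Wilson's plug traps an open set of orbits, and hence finitely many plugs intercept all of them. This argument is not available for conservative flows, where a plug can trap only a set of measure zero.

Accordingly, the Hamiltonian result, due to Ginzburg, \cite{Gi95,Gi97}, and Herman, \cite{He}, comes with an extra hypothesis. It asserts that a closed hypersurface in a symplectic manifold of dimension $2n\geq 6$ is $C^0$-close and isotopic to one without closed characteristics, \emph{provided that it has finitely many closed characteristics to begin with}. Kerman later found a simpler plug, \cite{Ke}, and Ginzburg and G\"urel proved a $C^2$-smooth version for $2n=4$ under the same hypothesis, \cite{GG03}. The hypothesis is very restrictive. For instance, it excludes every flow with a horseshoe. Its role is explained in the survey \cite[Sect.\ 2.2 and 3.1]{Gi99}, where the examples in $\R^{2n}$ are irrational ellipsoids and Laudenbach's hypersurfaces, \cite{La}. As far as we know, it has remained open whether the hypothesis can be dropped, even for convex hypersurfaces. Theorem \ref{thm:main} removes it.

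Our second result concerns dimension four, where we approximate an arbitrary hypersurface by smooth ones with finitely many closed characteristics. The closest earlier result is G.\ Kuperberg's theorem, \cite{Ku}, that every closed three-manifold carries some smooth non-singular volume-preserving flow with finitely many periodic orbits. That flow is obtained by surgery from a linear flow on the torus, whereas here the initial flow and the embedding are given.

In all dimensions the flows we construct are ergodic. This can be compared with Katok's ergodic perturbations of the round sphere, \cite{Ka}, which are $C^\infty$-small but start from a periodic flow, and with the Oxtoby--Ulam theorem, \cite{OU}, which starts from an arbitrary measure-preserving homeomorphism but produces only a homeomorphism.

The method grows out of the work of Ginzburg and G\"urel on leafwise intersections, \cite{GG15}. They observed that a plug whose cores are circles, as in \cite{Ci}, can be made arbitrarily thin without changing its dynamics. We drop the mirror symmetry of their plug and find that a form of this principle survives: the plug can be made arbitrarily thin while its monodromy, now non-trivial and discontinuous, stays fixed. With such plugs we replace the original dynamics altogether, instead of trapping its periodic orbits.

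\subsection{Main results}

A \emph{Hamiltonian structure} on a manifold $M^{2n-1}$ is a closed two-form $\omega$ of rank $2n-2$. An example is the restriction of a symplectic form to a hypersurface. The \emph{characteristics} of $\omega$ are the leaves of $\ker\omega$. We call $\omega$, or the hypersurface, \emph{ergodic} if every measurable union of characteristics has zero or full Lebesgue measure. For a regular energy level this is ergodicity of the Hamiltonian flow with respect to the Liouville measure. Two Hamiltonian structures are \emph{homotopic} if they are joined by a path of Hamiltonian structures in a fixed cohomology class. Smooth means $C^\infty$.

\begin{Theorem}
\label{thm:main}
Let $M$ be a closed connected orientable hypersurface in a symplectic manifold $(W^{2n},\sigma)$, $2n\geq 6$, and let $\mathcal U$ be a $C^0$-neighborhood of the inclusion $i_0\colon M\to W$. Then there is a smooth isotopy of embeddings $i_s\in\mathcal U$, $s\in[0,1]$, such that the hypersurface $i_1(M)$ has no closed characteristics and is ergodic.
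\end{Theorem}

Nothing is assumed about $W$ or the class $[\sigma|_M]$, and $M$ need not separate $W$. The $C^0$-topology cannot be replaced by the $C^1$-topology. Indeed, a hypersurface $C^1$-close to the round sphere is star-shaped and hence has a closed characteristic, \cite{Ra}.

\begin{Theorem}
\label{thm:four}
For $2n=4$, under the same assumptions, the isotopy $i_s\in\mathcal U$ can be chosen so that $i_1(M)$ has finitely many closed characteristics and is ergodic.
\end{Theorem}

Our construction does leave closed characteristics in dimension four. However, $i_1(M)$ meets the hypothesis of the result from \cite[Sect.\ 2]{GG03} quoted above. Thus every closed orientable hypersurface in a symplectic four-manifold is $C^0$-close and isotopic to a $C^2$-smooth one without closed characteristics.

Recall McDuff's $h$-principle, \cite{Mc} (see also \cite{EM} and \cite[Sect.\ 2.6]{CV}): on a closed odd-dimensional manifold, the inclusion of the space of Hamiltonian structures in a given cohomology class into the space of all two-forms of maximal rank is a weak homotopy equivalence. Combining it with the theorems, we see that the absence of closed characteristics imposes no topological restrictions.

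\begin{Corollary}
\label{cor:h}
Let $M$ be a closed connected orientable manifold of odd dimension at least five, and let $a\in H^2(M;\R)$. Every two-form of maximal rank on $M$ can be deformed, through such forms, to an ergodic Hamiltonian structure in the class $a$ without closed characteristics. In dimension three the same holds with finitely many closed characteristics.
\end{Corollary}

\begin{proof}
Deform the form to a Hamiltonian structure $\omega$ in the class $a$, and let $\eta$ be a one-form which does not vanish on $\ker\omega$. The form $\sigma=\omega+d(y\eta)$ is symplectic on $M\times(-\eps,\eps)$, where $y$ is the second coordinate. The required structure is $i_1^*\sigma$.
\end{proof}

\begin{Remark}
Let $c$ be a regular value of a proper smooth function $F$ on $W^{2n\geq 6}$. Apply Theorem \ref{thm:main} to each component of $\{F=c\}$ and extend the isotopy to an ambient one supported near this level. We obtain a smooth function, uniformly close to $F$, for which the level $c$ is regular and carries no periodic orbits.
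\end{Remark}

\subsection{Outline of the proofs}

Choose a finite union $\Sigma$ of disjoint transverse balls meeting all characteristics of $M$. The return map $\Phi\colon\Sigma\to\Sigma$ is a discontinuous, piecewise symplectic bijection. Our plugs allow us to compose $\Phi$ with any \emph{twist}. This is a map which rotates the concentric spheres of a symplectic ball along the Hopf circles and is the identity outside the ball; it may jump at the boundary. The rotation angle is the derivative of a function whose size is the thickness of the plug. Since the angle matters only modulo $\Z$, this function can be taken to be a very fine sawtooth.

We then show that there is a product of twists $g$ such that $\Phi g$ is a tower over a two-point extension of an irrational translation of a torus. Commutators of twists yield all even permutations of congruent pieces of $\Sigma$. Apart from a parity, which is absorbed by the two-point extension, the only obstruction to finding $g$ is therefore an ``index'' of $\Phi$ in a certain abelian group. The index is invariant under homotopy and under cutting and pasting of $M$, and a cobordism argument shows that it is zero.

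Once the plugs are inserted, all closed characteristics lie in their cores. There are infinitely many of them, but they fill a set of codimension one. A set of this size can be trapped by finitely many further plugs.

The algebra here is borrowed from the theory of topological full groups. The commutator argument follows Nekrashevych's treatment of the alternating full group, \cite{Ne}, and our index is a variant of Matui's, \cite{Ma}; see also \cite{KLMMS}. The cobordism argument is modeled on the theory of cut-and-paste invariants, \cite{KKNO}. Twisted volume-preserving plugs appear in \cite{Ku}, and trapping orbits by irrational tori goes back to \cite{Wi}; cf.\ \cite{He,Ke}.

In Section \ref{sec:plugs} we construct the plugs and deduce Theorems \ref{thm:main} and \ref{thm:four} from Proposition \ref{prop:key}, which provides the map $g$. Section \ref{sec:key} contains the proof of the proposition.

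\section{Thin symplectic plugs}
\label{sec:plugs}

From now on $m=n-1\geq 1$. We will often use two standard facts.
\begin{itemize}
\item[(G1)] Any two germs of cooriented hypersurfaces in symplectic manifolds of the same dimension are symplectomorphic.
\item[(G2)] In a connected symplectic manifold $V$, finitely many germs of symplectomorphisms, at distinct points and with distinct values, are the germs of one element of the group $\Ham(V)$ of compactly supported Hamiltonian diffeomorphisms.
\end{itemize}
For (G1), complete a defining function to Darboux coordinates. For (G2), first move the points to their images. Then join each remaining germ to its linear part by rescaling, join the linear part to $\id$, and cut off the generating Hamiltonian.

\subsection{Plugs}

Let $K(w)=\pi\sum a_l|w_l|^2$ on $(\C^m,\sigma_0)$, where $a_l>0$, and let $N=\{K=1\}$. We write $w\neq 0$ as $\sqrt{x}\,\nu$ with $x=K(w)$ and $\nu\in N$. Then $\sigma_0=d(x\alpha)$, where $\alpha$ is the standard contact form on $N$. The Reeb field $R$ of $\alpha$ generates the flow $\varphi_K^s(w)=(e^{2\pi i a_ls}w_l)$. Set
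$$
E=\{K\leq b\},\qquad P=E\times[-T,T],
$$
and regard $P$ as the subset $y=0$ of $P\times\R$ with the form $\sigma=\sigma_0+dy\wedge dt$. A plug is determined by the following data. All functions except $S$ are smooth.
\begin{itemize}
\item[(P1)] A finite set $Z\subset(0,b)$ and functions $h$ and $u$ on $[0,b]$. Here $h(x)=x$ near $0$ and $b$, $h'>0$ outside $Z$, and $h-z$ vanishes to infinite order at every $z\in Z$. The function $u$ is supported in $(0,b)$ and $u'\neq 0$ on $Z$.
\item[(P2)] An even function $\chi\colon[-T,T]\to[0,1]$, vanishing near $0$ and $\pm T$, such that $J=\{\chi=1\}$ is non-empty.
\item[(P3)] A function $\gamma\colon N\to[0,1]$ depending only on $|w_1|,\ldots,|w_m|$. We set $\Gamma=\{\gamma=1\}$.
\item[(P4)] Functions $S$ on $[0,b]$ and $\beta$ on $[-T,T]$, of one of two kinds. In the first case $S\equiv 0$ and $\beta\equiv 0$. In the second case $\gamma\equiv 1$; the function $\beta$ is supported in $J$ and has integral one; and $S$ is continuous, vanishes near $b$, and is smooth on each of the closed intervals into which $Z$ divides $[0,b]$.
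\end{itemize}
Set
$$
H=x+\gamma(\nu)\chi(t)\big(h(x)-x\big),\qquad
f=t\chi(t)u(x)+\beta(t)S\big(h(x)\big).
$$
The function $S\circ h-S(z)$ vanishes to infinite order on both sides of $z\in Z$, and hence $f$ is smooth. As in \cite{GG15}, we define $j\colon P\to P\times\R$ by
\begin{equation}
\label{eq:j}
j(x,\nu,t)=(H,\nu,t,-f).
\end{equation}
Near $w=0$ we have $H=x$, so $j$ is a smooth graph there. Since $d\gamma(R)=0$, there is a unique vector field $Y$ on $N$ with $\alpha(Y)=0$ and $i_Yd\alpha=d\gamma$.

\begin{Lemma}
\label{lemma:embed}
The map $j$ is an embedding, equal to the inclusion near $\p P$. The kernel of $j^*\sigma$ is spanned by
\begin{equation}
\label{eq:X}
X=H_x\frac{\p}{\p t}-H_t\frac{\p}{\p x}
+f_x\Big(R+\frac{\chi\cdot(h-x)}{H}\,Y\Big).
\end{equation}
Moreover, $j$ is isotopic to the inclusion relative to a neighborhood of $\p P$. The isotopy is arbitrarily $C^0$-small when $h-x$, $u$ and $\beta S$ are sufficiently $C^0$-small.
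\end{Lemma}

\begin{proof}
The derivative $H_x=1-\gamma\chi+\gamma\chi h'$ is non-negative and vanishes exactly on $Z\times\Gamma\times J$. On this set $f_x=tu'\neq 0$. Hence $H$ is strictly increasing in $x$, the map $j$ is an injective immersion, and $X\neq 0$. We have
$$
j^*\sigma=d(H\alpha-f\,dt)=dH\wedge\alpha+H\,d\alpha-f_x\,dx\wedge dt .
$$
Since $d\gamma(R)=d\gamma(Y)=0$, we get $dH(X)=0$. Therefore,
$$
i_Xj^*\sigma=f_x\big(-dH+\chi\cdot(h-x)\,d\gamma+H_x\,dx+H_t\,dt\big)=0.
$$
For the isotopy, replace $(H,f)$ in \eqref{eq:j} first by $(x,sf)$ and then by $\big((1-s)x+sH,f\big)$, where $s\in[0,1]$.
\end{proof}

\begin{Lemma}
\label{lemma:plug}
The set $D=Z\times\Gamma\times[-T,T]$ is invariant under $X$, and no orbit in $D$ joins $t=-T$ to $t=T$. Every other orbit crosses $P$. If it enters at $w\in E$, it exits at
\begin{equation}
\label{eq:mon}
\varphi_K^{S'(K(w))}(w).
\end{equation}
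The closed orbits of $X$ are the closed Reeb orbits in the sets $\{z\}\times\Gamma\times\{t\}$, where $z\in Z$ and $t\in J$.
\end{Lemma}

\begin{proof}
The functions $H$ and $\gamma$ are first integrals. For $z\in Z$, we have $H=z$ if and only if $x=z$. Thus $D$ is invariant. On $D$ we have $X=(1-\chi)\p/\p t+f_xR$, which gives the assertions about orbits in $D$. Along any other orbit, $dt(X)=H_x$ is bounded away from zero. Hence such an orbit crosses $P$.

If $S\equiv 0$, then $H$ is even and $f$ is odd in $t$. The reflection $t\mapsto -t$ then sends $X$ to $-X$, and the exit point equals the entrance point.

If $\gamma\equiv 1$, then $Y=0$. For $k\notin Z$, write the level $H=k$ as $x=x(k,t)$; this function is even in $t$. Along the orbit, $\nu$ follows the Reeb flow for the total time
$$
\int_{-T}^{T}\frac{f_x}{H_x}\,dt=\frac{d}{dk}\int_{-T}^{T}f\big(x(k,t),t\big)\,dt=S'(k).
$$
Indeed, the first term of $f$ is odd in $t$, and $h(x)=H=k$ on the support of $\beta$.
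\end{proof}

We call a plug \emph{thin} when the isotopy from Lemma \ref{lemma:embed} is $C^0$-small. For any $Z$, the functions $h-x$ and $u$ can be chosen arbitrarily small, so thinness depends only on $\beta S$. We need two types of plugs.

\smallskip\noindent\emph{Twisting plugs.}
Let all $a_l=1$, let $0<a<b$, and let $\vartheta\colon[0,a]\to\R$ be smooth. Consider the map
\begin{equation}
\label{eq:twist}
w\mapsto e^{2\pi i\vartheta(K(w))}w\ \text{ for }K(w)\leq a,\qquad w\mapsto w\ \text{ for }K(w)>a.
\end{equation}
Take $\gamma\equiv 1$, let $J$ be a pair of intervals, and fix $\beta$. Pick an integer $k>\max|\vartheta|$ and divide $[0,a]$ into intervals of length less than $\eps$. On each interval, set $S'=\vartheta+k$ up to some point and $S'=\vartheta-k$ after it. Choose this point so that $S$ vanishes at both ends of the interval. Set $S=0$ on $[a,b]$, and let $Z$ consist of all division points in $(0,a]$. Then $|S|\leq 2k\eps$. Since $\varphi_K^1=\id$, the maps \eqref{eq:mon} and \eqref{eq:twist} agree. Thus \emph{the map \eqref{eq:twist} is the monodromy of arbitrarily thin plugs}, away from finitely many spheres, which are trapped.

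\smallskip\noindent\emph{Trapping plugs.}
Let the numbers $a_l$ be rationally independent, let $Z=\{z\}$ and $S\equiv 0$, and let $J$ be a pair of points. The closed Reeb orbits on $N$ are the $m$ coordinate circles. For $m\geq 2$, choose $\gamma$ so that $\Gamma$ has non-empty interior and misses these circles. Then the plug has no closed orbits. For $m=1$, take $\gamma\equiv 1$; then it has two. In both cases the plug is as thin as we wish, its monodromy is $\id$, and it traps $\{z\}\times\Gamma$, which contains an open subset of a hypersurface in $E$.

\subsection{Sections and twists}

A \emph{ball} in a symplectic manifold $V^{2m}$ is the image of a closed round ball under a symplectic embedding of a neighborhood of it. A \emph{twist} of $V$ is a bijection given by \eqref{eq:twist} on a ball and equal to $\id$ elsewhere. Let $\CT(V)$ be the group of bijections of $V$ generated by all twists.

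Let $\omega$ be a Hamiltonian structure on a closed oriented manifold $M^{2m+1}$. Then $\ker\omega$ is oriented, and we fix a positive vector field $X$ spanning it. A \emph{transversal} is an embedded, not necessarily closed, hypersurface $V\subset M$ transverse to $X$. It is a symplectic manifold. A \emph{transverse ball} is a ball in a transversal. A \emph{section} is a finite disjoint union $\Sigma$ of transverse balls whose interior meets every orbit. By compactness, every sufficiently long orbit segment then meets the interior of $\Sigma$. Hence the first return map $\Phi_\Sigma\colon\Sigma\to\Sigma$ is a bijection, with return times bounded away from zero and infinity.

\begin{Lemma}
\label{lemma:sections}
{\rm (a)} Suppose that we are given a compact set $C\subset M$, a neighborhood $O$ of $C$, a number $\delta>0$, and finitely many transverse balls. Then $O$ contains finitely many transverse balls, disjoint from each other and from the given ones, such that the orbit of every point of $C$ meets the interior of one of them at a time in $(0,\delta)$.

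{\rm (b)} If $M$ is connected, any finite disjoint union of transverse balls is contained in a connected transversal.
\end{Lemma}

\begin{proof}
(a) Choose finitely many flow boxes $B_i\times[0,2\delta_i]\subset O$, with $2\delta_i<\delta$, whose lower halves cover $C$. We treat them one at a time. For $p\in B_i$, the segment $\{p\}\times(\delta_i,2\delta_i)$ meets the balls present so far in a finite set. Hence, for a small ball $B_p$ around $p$, the ball $B_p\times\{t\}$ misses them for an open set of $t\in(\delta_i,2\delta_i)$. Cover $B_i$ by the interiors of finitely many $B_p$ and place these at distinct heights.

(b) Join the boundaries of the balls by disjoint arcs. Let the arcs leave the balls within their transversals and otherwise avoid them. Since $\dim M\geq 3$, generic arcs are embedded and nowhere tangent to $X$. Along each arc, choose a complement to the plane spanned by the arc and $X$, tangent to the given transversals near the ends. Thickening the arcs in these directions to narrow bands, we obtain the required transversal.
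\end{proof}

In particular, sections exist. The theorems rest on the following result.

\begin{Proposition}
\label{prop:key}
Let $\omega$ be a Hamiltonian structure on a closed connected oriented manifold $M^{2m+1}$, $m\geq 1$. There exist a section $\Sigma$, a transversal $V\supset\Sigma$, and $g\in\CT(V)$ equal to $\id$ outside $\Sigma$, such that $\Phi_\Sigma\circ g\colon\Sigma\to\Sigma$ has no periodic points and is ergodic with respect to $\omega^m$.
\end{Proposition}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:four}}

Let us first explain how plugs are inserted. Let $V$ be a transversal in the hypersurface $M\subset W$, and let $E_1,\ldots,E_k$ be symplectically embedded ellipsoids in a relatively compact open set $V_0\subset V$. For small $\delta$, the flow embeds $V_0\times[0,\delta]$ into $M$. Pick disjoint closed intervals $I_1<\cdots<I_k$ in $(0,\delta)$. By the neighborhood theorem for hypersurfaces, \cite{Go}, the boxes $P_i=E_i\times I_i$ have disjoint thickenings $P_i\times[-\eps,\eps]\subset W$ in which $\sigma=\sigma_0+dy\wedge dt$ and $M=\{y=0\}$. We replace each $P_i$ by a thin plug $j_i(P_i)$. By Lemma \ref{lemma:embed}, this changes $M$ by an arbitrarily $C^0$-small isotopy.

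\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:four}]
\emph{Step 1: Twisting.} Let $\Sigma$, $V$ and $g=g_k\cdots g_1$ be as in Proposition \ref{prop:key}, where the $g_i$ are twists. Insert twisting plugs with monodromies $g_1,\ldots,g_k$, taking $V_0\supset\Sigma$. Denote the resulting hypersurface by $M'$, and the union of the sets $D$ of these plugs by $D'$. The set $D'$ is a compact subset of a hypersurface $\hat D\subset M'$ tangent to the characteristics. The union of the characteristics meeting $D'$ is covered by the images of $\hat D$ under the flow at rational times. Hence it has measure zero.

Consider a characteristic which misses $D'$. Whenever it enters the box at $(p,0)\in V_0\times\{0\}$, it leaves at $(g(p),\delta)$. Recall that $g=\id$ outside $\Sigma$. Therefore this characteristic meets $\Sigma$, and its consecutive intersections with $\Sigma$ form an orbit of $\Phi_\Sigma g$. It follows that the characteristic is not closed and that $M'$ is ergodic.

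By Lemma \ref{lemma:plug}, a characteristic which meets $D'$ stays in $D'$ for all positive or for all negative time. Thus all closed characteristics of $M'$ are contained in $D'$.

\emph{Step 2: Trapping.} Let $\Sigma'$ be a section of $M'$, contained in a transversal $V'$. The compact set $A=D'\cap\Sigma'$ meets every closed characteristic. Since $\hat D$ is tangent to the characteristics, it is transverse to $V'$. Thus $A$ lies in the hypersurface $\hat D\cap V'$ of $V'$.

Let $p\in A$. By (G1) and (G2), the ellipsoid $E$ of a trapping plug, with $b$ small, can be symplectically embedded into $V'$ so that the image of $\{z\}\times\Gamma$ contains a neighborhood of $p$ in $\hat D\cap V'$. Finitely many such images cover $A$. Insert the corresponding trapping plugs into $M'$, and call the result $M''$.

The new plugs have trivial monodromy. Hence a characteristic of $M''$ which misses their sets $D$ coincides, outside these plugs, with a characteristic of $M'$. The latter misses $A$, for otherwise the former would be trapped. So neither is closed. As in Step 1, the remaining characteristics fill a set of measure zero, and the closed ones among them are contained in the trapping plugs. Consequently, $M''$ is ergodic. It has no closed characteristics when $m\geq 2$, and two for each trapping plug when $m=1$. Both steps are arbitrarily $C^0$-small isotopies, and the proof is complete.
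\end{proof}

\section{Proof of Proposition \ref{prop:key}}
\label{sec:key}

\subsection{Piecewise symplectic maps}

A \emph{piece} of a symplectic manifold $V^{2m}$ is a relatively compact set which, near every point of $V$, is a finite Boolean combination of sets $\{\rho\leq 0\}$, where $\rho$ is a smooth function without critical points. Pieces may have empty interior, and we do not discard sets of measure zero. Finite unions, intersections and differences of pieces are pieces. Every piece has a finite partition into arbitrarily small pieces.

An injective map from a piece $A$ to a symplectic $2m$-manifold is \emph{piecewise symplectic} if $A$ has a finite partition into pieces $A_i$ such that the map extends from each $A_i$ to a symplectic embedding of a neighborhood of $\bar A_i$. By compactness, this can be checked near each point of $\bar A$. Such maps send pieces to pieces, and their inverses and compositions are again piecewise symplectic. Let $\CF(V)$ be the group of bijections of $V$ which are piecewise symplectic on some piece and equal to $\id$ outside it. It contains $\CT(V)$ and $\Ham(V)$.

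Suppose that $\psi_1,\ldots,\psi_k\colon A\to V$ are piecewise symplectic maps with disjoint images. A permutation $\pi$ of $\{1,\ldots,k\}$ then gives an element $\pi_A\in\CF(V)$, which sends $\psi_i(p)$ to $\psi_{\pi(i)}(p)$ and fixes all other points. We call $\pi_A$ a \emph{swap} when $\pi$ is a transposition, and a \emph{$3$-cycle} when $\pi$ is a $3$-cycle. Swaps generate a normal subgroup $\CS(V)$ of $\CF(V)$, and $3$-cycles generate a normal subgroup $\CA(V)$.

We need two theorems of Banyaga, \cite{Ba}. The first is fragmentation: $\Ham(V)$ is generated by the subgroups $\Ham(U)$, where $U$ runs through any given cover of $V$ by open balls. The second is that, for an open ball $U$, the kernel of the Calabi homomorphism $\Ham(U)\to\R$ is a simple group.

\begin{Lemma}
\label{lemma:ham}
We have $\Ham(V)\subset\CT(V)$.
\end{Lemma}

\begin{proof}
By fragmentation, we may assume that $V$ is an open ball. A twist with $\vartheta=0$ near $a$ belongs to $\Ham(V)$. Such twists generate a normal subgroup of $\Ham(V)$, because the image of a ball is a ball. For a fixed ball, the Calabi invariant of the twist is a non-zero linear functional of $\vartheta$. Thus the subgroup maps onto $\R$ and meets the kernel of the Calabi homomorphism non-trivially. By simplicity, it is the whole group.
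\end{proof}

The next lemma is where discontinuous twists are needed.

\begin{Lemma}
\label{lemma:alt}
If $V$ is connected, then $\CA(V)\subset\CT(V)$.
\end{Lemma}

\begin{proof}
In a Darboux chart, fix a small vector $v\neq 0$, and let $\psi_1,\ldots,\psi_5$ send $p$ to
$$
p,\qquad 2v-p,\qquad -2v-p,\qquad p+4v,\qquad p-4v,
$$
respectively. Let $U$ be an open ball around $0$ such that the sets $\psi_i(\bar U)$ are disjoint. By (G2), we can take $U$ so small that each permutation of the five copies of $U$ is the restriction of an element of $\Ham(V)$.

Call a piece $A$ of $U$ \emph{good} if $\pi_A\in\CT(V)$ for all even permutations $\pi$. By the choice of $U$ and Lemma \ref{lemma:ham}, it suffices to check this for one $3$-cycle. The image of a good piece under $\phi\in\Ham(U)$ is good, as one sees by conjugating with $\prod_i\psi_i\phi\psi_i^{-1}$. Furthermore,
$$
[\pi_A,\pi'_{A'}]=[\pi,\pi']_{A\cap A'},\qquad
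\pi_{A\setminus A'}=\pi_A\pi_{A\cap A'}^{-1},\qquad
\pi_{A\cup A'}=\pi_{A\setminus A'}\pi_{A'} .
$$
The alternating group on five letters is perfect. Hence intersections, differences and unions of good pieces are good.

Let us find one good piece. Let $B_\pm$ be the balls centered at $\pm v$, of radius so slightly larger than $|v|$ that the lens $L=B_+\cap B_-$ lies in $U$. The twists $r_\pm$ of $B_\pm$ with $\vartheta\equiv 1/2$ are given on these balls by $\psi_2$ and $\psi_3$. On $L\cup\psi_2(L)\cup\psi_3(L)$ they act as $(12)_L$ and $(13)_L$. On the complement they are involutions moving disjoint sets. Therefore $(r_+r_-)^2$ is a $3$-cycle on the copies of $L$, and $L$ is good.

Now let $q\in U$. By (G2), the images of $L$ under $\Ham(U)$ which contain $q$ in their interior have only $q$ in common. Since they are compact, $q$ has arbitrarily small good neighborhoods. By (G1) and (G2), applied to a smooth boundary point of $L$, every germ $\{\rho\leq 0\}$ with $\rho(q)=0$ is the germ of a good piece. Thus the intersection of any piece with a small good neighborhood of $q$ is good. By compactness, all pieces of $U$ are good.

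Finally, consider an arbitrary $3$-cycle, given by $\eta_1,\eta_2,\eta_3\colon A\to V$. Subdividing $A$, we may assume that the maps $\eta_i$ extend to symplectic embeddings near $\bar A$. It suffices to treat the part $A'$ of $A$ in a small neighborhood of a point $p\in\bar A$. The points $\eta_i(p)$ may coincide. Choose symplectic germs $\eta_4$ and $\eta_5$ at $p$ whose values differ from these points and from each other. For $i=1,2,3$ and $A'$ close to $p$, (G2) shows that $(i\,4\,5)_{A'}$ is conjugate under $\Ham(V)$ to a $3$-cycle on the copies of a piece of $U$. Hence it lies in $\CT(V)$. These three $3$-cycles generate the alternating group on five letters, and so $(1\,2\,3)_{A'}\in\CT(V)$.
\end{proof}

\subsection{The index}

The group $\CF(\R^{2m})/\CS(\R^{2m})$ is abelian. Indeed, let $F$ and $G$ be equal to $\id$ outside a piece $A$, and let $s$ swap $A$ with a distant translate. Then $sFs$ has the same class as $F$ and commutes with $G$. Denote by $\mathcal I$ the quotient of this abelian group by the image of $\Ham(\R^{2m})$.

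Let $F$ be a piecewise symplectic bijection of a piece $A$ of any symplectic $2m$-manifold. Choose a piecewise symplectic map $\iota\colon A\to\R^{2m}$. We define the \emph{index} $\ind F\in\mathcal I$ as the class of $\iota F\iota^{-1}$, extended by $\id$. Two choices of $\iota$ with disjoint images give maps conjugate by a swap, and so the index is independent of $\iota$. It is invariant under piecewise symplectic conjugation and additive under composition and disjoint union. It vanishes on swaps and on compactly supported Hamiltonian diffeomorphisms of an open ball.

\begin{Lemma}
\label{lemma:induced}
Let $A_0\subset A$ be a piece such that every point of $A\setminus A_0$ enters $A_0$ within $k$ iterations of $F$. Then the first return map of $F$ to $A_0$ is piecewise symplectic and has the same index as $F$.
\end{Lemma}

\begin{proof}
Set $C=F^{-1}(A_0)\setminus A_0$, and let $s$ swap $C$ and $F(C)$ by means of $F$. The map $sF$ is the identity on $C$. On $A\setminus C$ it is the first return map of $F$, and it satisfies the hypothesis with $k-1$ in place of $k$. The lemma follows by induction.
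\end{proof}

Now let $\Sigma$ be a section of a Hamiltonian structure on a closed oriented manifold $M$, possibly disconnected. We claim that $\Phi_\Sigma$ is piecewise symplectic. Follow the orbit of $p\in\Sigma$ until it returns to the interior of $\Sigma$. Let $\phi_1,\ldots,\phi_k$ be the germs at $p$ of the holonomy maps to its successive intersections with $\Sigma$. They are symplectic, and near $p$ we have $\Phi_\Sigma=\phi_i$ on
$$
\Sigma\cap\phi_i^{-1}(\Sigma)\setminus\bigcup_{l<i}\phi_l^{-1}(\Sigma).
$$
This proves the claim.

If $\Sigma$ and $\Sigma'$ are disjoint sections, then $\Phi_\Sigma$ and $\Phi_{\Sigma'}$ are first return maps of $\Phi_{\Sigma\cup\Sigma'}$, and hence have the same index. By Lemma \ref{lemma:sections}, any two sections are disjoint from a third. Therefore,
$$
\ind(M,\omega):=\ind\Phi_\Sigma
$$
is well defined. It is additive under disjoint union and changes sign with the orientation.

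\begin{Lemma}
\label{lemma:props}
The index has the following properties.
\begin{itemize}
\item[(i)] Homotopic Hamiltonian structures have the same index.
\item[(ii)] Let $\Delta$ be a closed manifold. Suppose that $M$ contains two disjoint open collars $\Delta\times(-1,1)$, and that the involution $\varsigma$ exchanging them preserves $\omega$ and the orientation. Cut $M$ along both copies of $\Delta\times\{0\}$ and reglue crosswise. The resulting manifold $M^\times$ has the same index as $M$.
\item[(iii)] A round sphere in $\R^{2m+2}$ has index zero.
\end{itemize}
\end{Lemma}

\begin{proof}
(i) It suffices to compare $\omega$ with $\omega+d\mu$, where $\mu$ is $C^\infty$-small. Flow boxes persist under small changes of $\omega$. Using a partition of unity, we may therefore assume that $\mu$ is supported inside a flow box $B\times[0,\delta]$, where $B$ is a transverse ball. For $s\in[0,1]$, the characteristics of $\omega+s\,d\mu$ cross the box. Their holonomy maps $\phi_s$ form a compactly supported symplectic isotopy of the open ball. It is Hamiltonian, because $H^1_c(\R^{2m})=0$. By Lemma \ref{lemma:sections}, there is a common section consisting of $B\times\{0\}$ and balls disjoint from the box. The two return maps are $\Phi_\Sigma$ and $\Phi_\Sigma\phi_1$.

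(ii) Let $u$ be the collar coordinate. Shrinking the collars, we may assume that $X$ is $\varsigma$-invariant. Apply Lemma \ref{lemma:sections}(a) to the set $\{|u|\leq 3/4\}$ within the first collar, and copy the balls to the second. Then apply it to the complement of $\{|u|<3/4\}$, using balls outside $\{|u|\leq 1/2\}$. We obtain a section $\Sigma$ with arbitrarily short return times, in which the balls meeting $\{|u|\leq 1/2\}$ are permuted by $\varsigma$.

Shifting the cut does not change $M^\times$. By Sard's theorem, we may thus assume that $0$ and $\pm c$, for some $c\in(1/4,1/3)$, are regular values of $u$ on $\Sigma$. Then
$$
\Sigma^+=\Sigma\cap\{0\leq u\leq c\}\quad\text{and}\quad\Sigma^-=\Sigma\cap\{-c\leq u<0\}
$$
are $\varsigma$-invariant pieces. Identify $M^\times$ with $M$ as a set, assigning the cut to the side $u\geq 0$. The balls of $\Sigma$ reassemble into a section of $M^\times$, and its identification with $\Sigma$ is piecewise symplectic.

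A short orbit segment of $M^\times$ in the collars has the same projection to $\Delta\times(-1,1)$ as the corresponding segment of $M$. It changes collars each time it changes sides. Hence the new return map is $\varsigma\Phi_\Sigma$ on the piece
$$
C=\big(\Sigma^+\cap\Phi_\Sigma^{-1}(\Sigma^-)\big)\cup\big(\Sigma^-\cap\Phi_\Sigma^{-1}(\Sigma^+)\big)
$$
and $\Phi_\Sigma$ elsewhere. Since $\Phi_\Sigma(C)$ is $\varsigma$-invariant, the two return maps differ by a swap.

(iii) The Hopf map $\pi$ restricts to a local symplectomorphism from any transversal to $\CP^m$. Partition $\Sigma$ into pieces $A_i$ near whose closures $\pi$ is injective. The union of the pieces $A_i\setminus\pi^{-1}\pi(A_1\cup\cdots\cup A_{i-1})$ meets every Hopf circle exactly once. The first return map to this union is $\id$, and Lemma \ref{lemma:induced} applies.
\end{proof}

\subsection{Vanishing of the index}

\begin{Lemma}
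\label{lemma:boundary}
The boundary of a compact symplectic manifold $W_0^{2n}$ has index zero.
\end{Lemma}

\begin{proof}
For $0\leq\lambda\leq 2n$, fix a quadratic form $q_\lambda$ of Morse index $\lambda$ on $\R^{2n}$ which is a signed sum of squares of the coordinates. Let $\rho$ be a Morse function on $W_0$ with distinct critical values and with $\p W_0$ as its regular top level. Compose $\rho$ with a diffeomorphism supported near the critical points, so that near each of them $\rho=c+q_\lambda$ in a Darboux chart.

Orient the regular levels of $\rho$ as boundaries of sublevel sets. Isotopic hypersurfaces carry homotopic Hamiltonian structures. By Lemma \ref{lemma:props}(i), the index of a level can thus change only at a critical value. We claim that the jump is an element $\kappa_\lambda\in\mathcal I$ which depends only on $\lambda$, and not on $W_0$ or $\rho$.

Consider two critical points of Morse index $\lambda$, of functions $\rho_1$ and $\rho_2$, with critical values $c_1$ and $c_2$. Choose $r$ so that both charts contain the ball of radius $2r$, and let $\eps\ll r^2$. Set $M_i^-=\{\rho_i=c_i-\eps\}$. By the standard construction, \cite[Sect.\ 3]{Mi63}, the level $\{\rho_i=c_i+\eps\}$ is isotopic to the regular level
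$$
M_i^+=\{\rho_i-\mu=c_i-\eps\},
$$
where $\mu$ is supported in the ball of radius $r/2$ and is the same for $i=1,2$. Cut $M_1^+\sqcup M_2^-$ along its intersections with the spheres of radius $r$, and reglue crosswise. The result is $M_1^-\sqcup M_2^+$. The claim now follows from Lemma \ref{lemma:props}(ii).

By Lemma \ref{lemma:props}(iii), $\kappa_0=0$. Creating a cancelling pair of critical points, we get a function on the round ball with exactly three critical points, of indices $0$, $\lambda$ and $\lambda+1$. Hence $\kappa_0+\kappa_\lambda+\kappa_{\lambda+1}=0$ for $0\leq\lambda<2n$. Thus all jumps vanish, and $\ind\p W_0=0$.
\end{proof}

This suffices for hypersurfaces in $\R^{2n}$. In general we also use Gromov's $h$-principle (see \cite{EM}): on an open manifold, every non-degenerate two-form can be deformed through such forms to a symplectic form in any given cohomology class. The topological part of the next proof is standard.

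\begin{Lemma}
\label{lemma:zero}
Every Hamiltonian structure $\omega$ on a closed connected oriented manifold $M^{2n-1}$ has index zero.
\end{Lemma}

\begin{proof}
Let $\eta$ be a one-form with $\eta(X)>0$. The non-degenerate form $\omega+dy\wedge\eta$ makes $TM\oplus\R$ a complex vector bundle. Write $[\omega]$ as a real linear combination of integral classes, and represent these by a map $M\to(\CP^\infty)^k$. The complex bordism groups of a point vanish in odd degrees, \cite{Mi60}. The same then holds for $(\CP^\infty)^k$, which has only even-dimensional cells. Hence $M$ bounds a compact connected oriented manifold $W_0$ to which both $[\omega]$ and the stable complex structure extend.

Since $\mathrm U/\mathrm U(n)$ is $2n$-connected, this structure is given by a complex bundle $\mathcal E$ of rank $n$ which extends $TM\oplus\R$ and is stably isomorphic to $TW_0$ relative to $M$. Since $\mathrm{SO}/\mathrm{SO}(2n)$ is $(2n-1)$-connected, the real bundles $\mathcal E$ and $TW_0$ are isomorphic, relative to $M$, outside a ball. Over the ball they differ by an element of the kernel of $\pi_{2n-1}\mathrm{SO}(2n)\to\pi_{2n-1}\mathrm{SO}$, that is, by a multiple of $TS^{2n}$.

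Take the connected sum of $W_0$ with a stably parallelizable manifold of Euler characteristic $e$, and extend $\mathcal E$ trivially. This changes the multiple by $(e-2)/2$. Using $S^2\times S^{2n-2}$ and $S^1\times S^{2n-1}$, we can make it zero. Then $\omega+dy\wedge\eta$ extends to a non-degenerate two-form on $W_0$.

Apply Gromov's $h$-principle to $W_0$ with an open collar attached. We obtain a symplectic form on $W_0$ whose restriction to $M$ is cohomologous to $\omega$ and is joined to $\omega$ by forms of maximal rank. By McDuff's $h$-principle, the two Hamiltonian structures are homotopic. It remains to use Lemmas \ref{lemma:props}(i) and \ref{lemma:boundary}.
\end{proof}

\subsection{Construction of the map $g$}

\emph{Step 1: The model.} Let $\Sigma$ be any section of $M$. In a Darboux chart inside $\Sigma$, pick two disjoint translates $Q_1$ and $Q_2$ of a small cube $Q=[0,\ell)^{2m}$. Identify $Q$ with $\R^{2m}/\ell\Z^{2m}$. Let $\Lambda\colon Q\to Q$ be the translation by $\ell v$, where $1,v_1,\ldots,v_{2m}$ are rationally independent. It is piecewise symplectic and ergodic, and it has no periodic points. Its eigenvalues are $e^{2\pi i\langle k,v\rangle}$, $k\in\Z^{2m}$, so $-1$ is not among them.

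Let $F_0\colon\Sigma\to\Sigma$ be $\Lambda$ on both cubes and $\id$ elsewhere. The map $p\mapsto -p$ conjugates $\Lambda$ to $\Lambda^{-1}$, and hence $\ind F_0=2\ind\Lambda=0$.

Partition $\Sigma\setminus(Q_1\cup Q_2)$ into pieces $A_1,\ldots,A_k$, each admitting a piecewise symplectic map to $Q_1$. Let $s_i$ swap $A_i$ with its image, and set $s=s_k\cdots s_1$. A point $q\in Q_1\cup Q_2$, together with the points of the $A_i$ matched with it, forms a finite set. On this set, $s$ is a product of transpositions of $q$ with distinct points, and hence a single cycle. Thus every orbit of $s$ is finite and contains exactly one point of $Q_1\cup Q_2$. By Lemma \ref{lemma:zero}, the map
$$
G=\Phi_\Sigma^{-1}sF_0
$$
has index zero.

\smallskip\noindent\emph{Step 2: The transversal.} We claim that $G$, extended by $\id$, belongs to the group $\CT(V)\CS(V)$ for some connected transversal $V\supset\Sigma$.

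Fix a transverse ball $B_0$ disjoint from $\Sigma$. Moving it slightly along the flow, we get any number of copies $B_1,B_2,\ldots$, disjoint from each other, from $B_0$ and from $\Sigma$. Let $\iota\colon\Sigma\to\R^{2m}$ be piecewise symplectic. Since $\ind G=0$, we have $\iota G\iota^{-1}=G_1\cdots G_l$, where each $G_i$ is a swap or a Hamiltonian diffeomorphism. By fragmentation, we may assume that each Hamiltonian factor lies in $\Ham(U_i)$ for an open round ball $U_i$ smaller than $B_0$.

Let $C\subset\R^{2m}$ be a piece containing $\iota(\Sigma)$, the balls $U_i$, and all points moved by the swaps. Cut $C\setminus\iota(\Sigma)$ into small pieces and place them in $B_1,\ldots,B_r$, one in each. This extends $\iota^{-1}$ to a piecewise symplectic map $\kappa$ defined on $C$. By Lemma \ref{lemma:sections}(b), there is a connected transversal $V$ containing $\Sigma$ and $B_0,\ldots,B_r$.

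In $\CF(V)$, the map $G$ is the product of the maps $\kappa G_i\kappa^{-1}$. If $G_i$ is a swap, so is $\kappa G_i\kappa^{-1}$. If $G_i\in\Ham(U_i)$, then the swap of $\kappa(U_i)$ with a copy of $U_i$ in $B_0$ conjugates $\kappa G_i\kappa^{-1}$ into $\Ham(V)$. The claim follows from Lemma \ref{lemma:ham}.

\smallskip\noindent\emph{Step 3: Parity.} For a piece $A\subset Q$, let $\tau_A$ swap the copies of $A$ in $Q_1$ and $Q_2$. These involutions form a group $\CD$. Every swap in $V$ is a product of swaps of arbitrarily small sets. If $s'$ swaps two sufficiently small sets, they are piecewise symplectic copies of a piece $A\subset Q$ whose copies in $Q_1$ and $Q_2$ miss both of them. Then $s'\tau_A$ is an even permutation of four copies of $A$, and so it lies in $\CA(V)$. Hence $\CS(V)\subset\CA(V)\CD$.

By Step 2 and Lemma \ref{lemma:alt}, we conclude that $G\in\CT(V)\CD$. In other words,
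\begin{equation}
\label{eq:g}
g=G\tau_A\in\CT(V)
\end{equation}
for some piece $A\subset Q$. The cube $Q$ is the disjoint union of two translates of a box, and so $\tau_Q\in\CA(V)$. Therefore \eqref{eq:g} also holds with $Q\setminus A$ in place of $A$.

\smallskip\noindent\emph{Step 4: Dynamics.} The map $g$ is the identity outside $\Sigma$, and $\Phi_\Sigma g=sF_0\tau_A$. By the description of the orbits of $s$, every orbit of $\Phi_\Sigma g$ meets $Q_1\cup Q_2$ within a bounded number of steps. The first return map to this set is $F_0\tau_A$, that is, the skew product
$$
Q\times\Z_2\to Q\times\Z_2,\qquad (p,e)\mapsto\big(\Lambda(p),\,e+\mathbf 1_A(p)\big).
$$
It has no periodic points, because $\Lambda$ has none.

Suppose that the skew product is not ergodic, and take a non-constant bounded invariant function. Its even part with respect to $\Z_2$ is constant, since $\Lambda$ is ergodic. Its odd part is therefore $(-1)^e\phi(p)$ with $\phi\neq 0$ and
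$$
\phi\circ\Lambda=(-1)^{\mathbf 1_A}\phi .
$$
The function $|\phi|$ is invariant, and so it is a non-zero constant almost everywhere. If there were also such a function $\phi'$ for $Q\setminus A$, then $\phi\phi'$ would be an eigenfunction of $\Lambda$ with eigenvalue $-1$, which is impossible.

Replacing $A$ by $Q\setminus A$ if necessary, we may thus assume that the skew product is ergodic. Then $\Phi_\Sigma g$ is ergodic and has no periodic points. This proves Proposition \ref{prop:key}. \qed

\begin{thebibliography}{KLMMS}

\bibitem[Ba]{Ba} A. Banyaga, Sur la structure du groupe des diff\'eomorphismes qui pr\'eservent une forme symplectique, \emph{Comment. Math. Helv.} \textbf{53} (1978), 174--227.

\bibitem[Ci]{Ci} K. Cieliebak, Symplectic boundaries: creating and destroying closed characteristics, \emph{Geom. Funct. Anal.} \textbf{7} (1997), 269--321.

\bibitem[CV]{CV} K. Cieliebak, E. Volkov, First steps in stable Hamiltonian topology, \emph{J. Eur. Math. Soc.} \textbf{17} (2015), 321--404; arXiv:1003.5084.

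\bibitem[EM]{EM} Y. Eliashberg, N. Mishachev, \emph{Introduction to the $h$-Principle}, Amer. Math. Soc., 2002.

\bibitem[Gi95]{Gi95} V.L. Ginzburg, An embedding $S^{2n-1}\to\R^{2n}$, $2n-1\geq 7$, whose Hamiltonian flow has no periodic trajectories, \emph{Int. Math. Res. Not.} 1995, no.~2.

\bibitem[Gi97]{Gi97} V.L. Ginzburg, A smooth counterexample to the Hamiltonian Seifert conjecture in $\R^6$, \emph{Int. Math. Res. Not.} 1997, no.~13.

\bibitem[Gi99]{Gi99} V.L. Ginzburg, Hamiltonian dynamical systems without periodic orbits, in \emph{Northern California Symplectic Geometry Seminar}, Amer. Math. Soc., 1999; arXiv:math/9811014.

\bibitem[GG03]{GG03} V.L. Ginzburg, B.Z. G\"urel, A $C^2$-smooth counterexample to the Hamiltonian Seifert conjecture in $\R^4$, \emph{Ann. of Math.} \textbf{158} (2003), 953--976.

\bibitem[GG15]{GG15} V.L. Ginzburg, B.Z. G\"urel, Fragility and persistence of leafwise intersections, \emph{Math. Z.} \textbf{280} (2015), 989--1004.

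\bibitem[Go]{Go} M.J. Gotay, On coisotropic imbeddings of presymplectic manifolds, \emph{Proc. Amer. Math. Soc.} \textbf{84} (1982), 111--114.

\bibitem[He]{He} M.R. Herman, Examples of compact hypersurfaces in $\R^{2p}$, $2p\geq 6$, with no periodic orbits, in \emph{Hamiltonian Systems with Three or More Degrees of Freedom}, Kluwer, 1999.

\bibitem[KKNO]{KKNO} U. Karras, M. Kreck, W.D. Neumann, E. Ossa, \emph{Cutting and Pasting of Manifolds; SK-Groups}, Publish or Perish, 1973.

\bibitem[Ka]{Ka} A.B. Katok, Ergodic perturbations of degenerate integrable Hamiltonian systems, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} \textbf{37} (1973), 539--576.

\bibitem[Ke]{Ke} E. Kerman, New smooth counterexamples to the Hamiltonian Seifert conjecture, \emph{J. Symplectic Geom.} \textbf{1} (2002), 253--268.

\bibitem[Ku]{Ku} G. Kuperberg, A volume-preserving counterexample to the Seifert conjecture, \emph{Comment. Math. Helv.} \textbf{71} (1996), 70--97.

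\bibitem[KLMMS]{KLMMS} A. Kupers, E. Lemann, C. Malkiewich, J. Miller, R.J. Sroka, Scissors automorphism groups and their homology, arXiv:2408.08081.

\bibitem[La]{La} F. Laudenbach, Trois constructions en topologie symplectique, \emph{Ann. Fac. Sci. Toulouse Math.} \textbf{6} (1997), 697--709.

\bibitem[Ma]{Ma} H. Matui, Homology and topological full groups of \'etale groupoids on totally disconnected spaces, \emph{Proc. Lond. Math. Soc.} \textbf{104} (2012), 27--56.

\bibitem[Mc]{Mc} D. McDuff, Applications of convex integration to symplectic and contact geometry, \emph{Ann. Inst. Fourier} \textbf{37} (1987), 107--133.

\bibitem[Mi60]{Mi60} J. Milnor, On the cobordism ring $\Omega^*$ and a complex analogue, I, \emph{Amer. J. Math.} \textbf{82} (1960), 505--521.

\bibitem[Mi63]{Mi63} J. Milnor, \emph{Morse Theory}, Princeton University Press, 1963.

\bibitem[Ne]{Ne} V. Nekrashevych, Simple groups of dynamical origin, \emph{Ergodic Theory Dynam. Systems} \textbf{39} (2019), 707--732.

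\bibitem[OU]{OU} J.C. Oxtoby, S.M. Ulam, Measure-preserving homeomorphisms and metrical transitivity, \emph{Ann. of Math.} \textbf{42} (1941), 874--920.

\bibitem[Ra]{Ra} P.H. Rabinowitz, Periodic solutions of Hamiltonian systems, \emph{Comm. Pure Appl. Math.} \textbf{31} (1978), 157--184.

\bibitem[Wi]{Wi} F.W. Wilson, On the minimal sets of non-singular vector fields, \emph{Ann. of Math.} \textbf{84} (1966), 529--536.

\end{thebibliography}

\end{document}
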